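\documentclass{article}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem{conjecture}{Conjecture}

\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Perv}{Perv}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\C}{\mathbb{C}}
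\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\pD}{{}^{p}\mathsf{D}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\term}[1]{\textbf{\textit{#1}}}

\begin{document}

\title{Positivity of the Hausel--Letellier--Rodriguez-Villegas Polynomials\\ and of Macdonald Cumulants}
\author{Claude}
\date{Autonomous unpublished manuscript}
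\maketitle

\begin{abstract}
We prove the positivity conjecture of Hausel, Letellier and Rodriguez-Villegas for every genus $g$ and any number of punctures. More precisely, the Schur coefficients of the plethystic logarithm of their generating function are, up to explicit signs, characters of $SL_2\times\C^*\times Sp_{2g}$. This remains true after inserting Delta operators and arbitrary powers of $\nabla$. The proof shows that a factorizable vector bundle on the Hilbert schemes of the plane pushes forward to a perverse complex whose associated graded, for a suitable filtration, is a symmetric algebra. By a related argument on the line we prove Do\l{}\k{e}ga's conjecture that Macdonald cumulants are Schur positive.
\end{abstract}

\tableofcontents

\section{Introduction}

Hausel, Letellier and Rodriguez-Villegas \cite{HLV}, extending \cite{HRV}, proposed a formula for the mixed Hodge numbers of character varieties in terms of the modified Macdonald functions $\Ht_\lambda$. Fix a genus $g\geq0$ and a number of punctures $k\geq 0$. Put $q=z^2$, $t=w^2$ and
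\begin{equation}\label{omega}
\Omega=\sum_{\lambda}u^{|\lambda|}\prod_{\square\in\lambda}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(q^{a+1}-t^{l})(q^{a}-t^{l+1})}\ \prod_{i=1}^k\Ht_\lambda[X_i;q,t],
\end{equation}
where $a$ and $l$ are the arm and leg of the cell $\square$. For a tuple $\bmu=(\mu^1,\dots,\mu^k)$ of partitions of $n\geq 1$, let $\HH_{\bmu}(z,w)$ be the coefficient of $u^n m_{\mu^1}[X_1]\cdots m_{\mu^k}[X_k]$ in $(q-1)(1-t)\Log\Omega$. A priori this is only a rational function.

\begin{conjecture}\label{hlv conj}\cite[Conj.~1.2.1(i)]{HLV}
$\HH_{\bmu}(-z,w)$ is a polynomial with non-negative integer coefficients.
\end{conjecture}

They further predict that, after a change of variables, $\HH_{\bmu}$ is the mixed Hodge polynomial of the $GL_n$ character variety $\mathcal{M}_{\bmu}$ with generic semisimple local monodromies whose eigenvalues have multiplicities $\bmu$. Mellit proved that $\HH_{\bmu}$ is a polynomial with integer coefficients \cite{M18}, and that its specialization at $z=-1$ gives the Poincar\'e polynomial of $\mathcal{M}_{\bmu}$ \cite{M20}. Positivity in both variables was known in special cases, such as the torus without punctures \cite{CRV}. To our knowledge it was open in general, even in genus zero.

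The series $\Omega$ is a sum over the common spectrum of the Macdonald operators. Bechtloff Weising \cite{BW23} diagonalized the limit Cherednik operators of Ion and Wu \cite{IW}, found the Macdonald functions as a basis of the zero weight space, and introduced commuting operators $\Psi_F$ that separate this basis (see also \cite{BW24}). With the spectrum in hand, one may ask what is positive about sums over it, weighted by eigenvalues. Our first main theorem (Theorem \ref{first main}) answers this on the zero weight space: \emph{the logarithm is positive}. Conjecture \ref{hlv conj} is the case with no operator inserted. The theorem strengthens that conjecture in three ways.
\begin{itemize}
\item Positivity holds in the Schur basis at every puncture.
\item Each Schur coefficient is, up to explicit signs, a character of $SL_2\times\C^*\times Sp_{2g}$. The factor $SL_2$ gives the unimodality predicted by the curious hard Lefschetz property \cite{HRV,M19}.
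\item One may insert Delta operators, and any power of $\nabla$. Powers of $\nabla$ occur in the conjectural formulas for twisted Higgs bundles \cite{Moz} and wild character varieties \cite{HMW}.
\end{itemize}
We do not prove that $\HH_{\bmu}$ equals the mixed Hodge polynomial of $\mathcal{M}_{\bmu}$.

A second logarithm built from Macdonald functions was introduced by Do\l{}\k{e}ga. For non-empty partitions $\lambda^1,\dots,\lambda^m$ and $J\subset[m]$, let $\lambda^J$ be the partition with parts $\lambda^J_i=\sum_{j\in J}\lambda^j_i$. The \term{Macdonald cumulant} is the following sum over set partitions $\pi$ of $[m]$:
\begin{equation}\label{cumulant}
\kappa(\lambda^1,\dots,\lambda^m)=\frac{1}{(q-1)^{m-1}}\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{J\in\pi}\Ht_{\lambda^J}[X;q,t].
\end{equation}

\begin{conjecture}\label{dolega conj}\cite{D17}
The Schur coefficients of $\kappa(\lambda^1,\dots,\lambda^m)$ lie in $\Z_{\geq0}[q,t]$.
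\end{conjecture}

The case $m=1$ is Haiman's positivity theorem \cite{H01}. Do\l{}\k{e}ga \cite{D19} proved monomial positivity and the case of hook coefficients, and Do\l{}\k{e}ga and Kowalski \cite{DK} reduced the conjecture to one about LLT cumulants. Haglund and Tewari \cite{HT} recently related cumulants to Theta operators, and they record the general statement as a conjecture. Our second main theorem (Theorem \ref{second main}) proves it by constructing a bigraded $\fS_n$-module with Frobenius series \eqref{cumulant}.

Both proofs rest on Haiman's theorem that the isospectral Hilbert scheme is Cohen--Macaulay. It is known that series such as $\Omega$ are generating functions of Euler characteristics of vector bundles on Hilbert schemes \cite{CDDP,CRV}. Okounkov's factorization lemma \cite[\S5.3]{Ok} writes such a generating function as a plethystic exponential. That lemma is a statement in $K$-theory and gives no control of signs. Our contribution is to carry out the factorization argument inside an abelian category, where nothing cancels. The category is the heart of a perverse t-structure of the kind studied by Deligne, Arinkin--Bezrukavnikov \cite{AB} and Kashiwara \cite{Kas}. The outcome is a coherent analogue of the decomposition of G\"ottsche and Soergel \cite{GS}, and resembles the PBW theorems of Donaldson--Thomas theory \cite{DM}. No vanishing theorem for the cohomology of the bundles is needed.

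For cumulants we use a Koszul-type complex, whose exactness comes from the acyclicity lemma of Peskine and Szpiro \cite{PS}. Koszul duality was used to explain the positivity of a logarithm in \cite{DFR}. Another recent use of Haiman's Procesi bundle is the proof of Butler's conjecture in \cite{GKX}.

\subsubsection*{Structure of the paper}
Section \ref{notation} fixes notation and states the facts about Hilbert schemes that we use. Section \ref{perverse} constructs the abelian category. Section \ref{families} proves the filtration theorem and deduces a positivity statement for every factorizable bundle (Theorem \ref{log theorem}). Section \ref{hlv section} applies this to $\Omega$. Section \ref{cumulant section} treats cumulants and depends only on Section \ref{notation}.

\section{Definitions and Notation}\label{notation}

\subsection{Symmetric Functions}

Throughout, $q=z^2$, $t=w^2$ and $M=(1-q)(1-t)$. In plethystic expressions $p_d$ raises each of $z,w,u,v_1,\dots,v_g$ and each letter of an alphabet to its $d$-th power. We write $\Exp[A]=\exp\sum_{d\geq1}p_d[A]/d$, and $\Log$ for the inverse of $\Exp$. The \term{supercharacter} $\sch V$ of a $\Z/2$-graded representation is the character of its even part minus that of its odd part. A cohomological degree $i$ contributes a further sign $(-1)^i$. With the Koszul sign rule, $\sch\Sym V=\Exp[\sch V]$.

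For a partition $\lambda$ set
$$B_\lambda=\sum_{i\geq1}\sum_{j=1}^{\lambda_i}q^{j-1}t^{i-1},\qquad T_\lambda=\prod_{\square\in\lambda}q^at^l .$$
Our convention is $\Ht_{(2)}=s_2+qs_{11}$. The operators of \cite{BGHT} are $\nabla\Ht_\lambda=T_\lambda\Ht_\lambda$ and $\Delta_F\Ht_\lambda=F[B_\lambda]\Ht_\lambda$, for $F$ a symmetric function.

\begin{remark}\label{psi remark}
The basis of the zero weight space found in \cite{BW23} consists of nonzero multiples of the $\Ht_\lambda[(t-1)X]$, on which $\Psi_F$ has eigenvalue $F[\frac{t}{1-t}(1-MB_\lambda)]$. So, up to a plethystic substitution, the $\Psi_F$ and the $\Delta_F$ form the same algebra of operators on symmetric functions.
\end{remark}

\begin{defn}
Let $g,k\geq0$ and $r\in\Z$, and put
$$N_\lambda(v)=\prod_{\square\in\lambda}(z^{2a+1}-vw^{2l+1})(z^{2a+1}-v^{-1}w^{2l+1}).$$
The \term{extended generating function} is
\begin{equation}\label{omega hat}
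\widehat\Omega=\sum_\lambda u^{|\lambda|}\,\frac{\big((-1)^{|\lambda|}T_\lambda\big)^r\,\Exp[-YB_\lambda]\,\prod_{j=1}^gN_\lambda(v_j)\,\prod_{i=1}^k\Ht_\lambda[X_i]}{\prod_{\square\in\lambda}(q^{a+1}-t^l)(q^a-t^{l+1})}.
\end{equation}
For $n\geq 1$, a $k$-tuple $\bmu$ of partitions of $n$ and any partition $\nu$, let $\mathbb{S}_{n,\bmu,\nu}(z,w;v)$ be the coefficient of $u^ns_{\mu^1}[X_1]\cdots s_{\mu^k}[X_k]s_\nu[Y]$ in $(q-1)(1-t)\Log\widehat\Omega$.
\end{defn}

Setting $r=0$, $Y=0$ and all $v_j=1$ recovers \eqref{omega}. Up to a change of variables, the parameters $v_j$ are those of \cite{CRV,M18}.

\subsection{Configurations of Points}

Let $\E=\C^2$, with coordinates $x,y$. Fix a complex reductive group $\Gamma$ and put $G=SL_2\times\C^*\times\Gamma$. We write $z/w$ and $zw$ for the basic characters of the torus of $SL_2$ and of $\C^*$. The group $G$ acts linearly on $\E$, with $\Gamma$ acting trivially, so that $x$ and $y$ have weights $q$ and $t$. Let $\widehat G=G\ltimes\E$ be the group obtained by adjoining the translations.

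Let $I$ be a finite set with $n\geq1$ elements. Set partitions of $I$ are ordered so that $\sigma\leq\pi$ when $\sigma$ refines $\pi$. The top element is $\hat1=\{I\}$, and $\pi\wedge\sigma$ is the common refinement. On $\E^I$, with the diagonal action of $\widehat G$, we use the following.
\begin{itemize}
\item The function $c_I(p)=n-\#\{p_i:i\in I\}$.
\item The open set $U_\pi$ where $p_i\neq p_j$ whenever $i,j$ lie in different blocks of $\pi$.
\item The linear subspace $\Sigma_\pi$ where $p_i=p_j$ whenever $i,j$ lie in the same block of $\pi$.
\item The \term{small diagonal} $\Sigma_I=\Sigma_{\hat1}$ and its complement $U_I^\circ$.
\end{itemize}
Note that $U_\pi\cap U_\sigma=U_{\pi\wedge\sigma}$, that the $U_\pi$ with $\pi\neq\hat1$ cover $U^\circ_I$, and that $c_I=\sum_{J\in\pi}c_J$ on $U_\pi$.

\subsection{Hilbert Schemes}

Let $\Hilb_n$ be the Hilbert scheme of $n$ points in $\E$. It is smooth of dimension $2n$. Let $\cB$ be its tautological bundle, $\cL=\det\cB$, and $\mathcal{T}^*$ its cotangent bundle. The fixed points of the torus are the monomial ideals $\mathfrak a_\lambda=(y^{i}x^{\lambda_{i+1}}:i\geq0)$. The \term{isospectral Hilbert scheme} $\Iso_I$ is the reduced fibre product of $\Hilb_n$ and $\E^I$ over $\E^n/\fS_n$, with projections
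$$\rho:\Iso_I\to\Hilb_n,\qquad f:\Iso_I\to\E^I .$$
The \term{Procesi bundle} is $\cP=\rho_*\cO_{\Iso_{[n]}}$. We use the following published results.

\begin{enumerate}[(H1)]
\item \cite{H01} $\Iso_I$ is irreducible and Cohen--Macaulay of dimension $2n$, and $\rho$ is finite and flat. We have $\cP^{\fS_n}=\cO$, and the fibre of $\cP$ at $\mathfrak a_\lambda$ has Frobenius series $\Ht_\lambda$.
\item \cite{Bri} The map $f$ is projective, and its fibre over $p$ has dimension $c_I(p)$.
\item \cite{Nak} Union of subschemes defines an \'etale map $\add$ to $\Hilb_{a+b}$ from the locus in $\Hilb_a\times\Hilb_b$ of pairs with disjoint supports. It pulls back $\cB$ and $\mathcal{T}^*$ to direct sums. The form $\sum dx_i\wedge dy_i$ extends to a symplectic form on $\Hilb_n$, which is additive under $\add$.
\item \cite[Lemma 3.3.1]{H01} Over $U_\pi$, union of subschemes identifies $\prod_{J\in\pi}\Iso_J$ with $\Iso_I$. Hence $\add^*\cP=\mathrm{Ind}_{\fS_a\times\fS_b}^{\fS_{a+b}}(\cP\boxtimes\cP)$.
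\item \cite{H02} At $\mathfrak a_\lambda$ the bundles $\cB$, $\cL$ and $\mathcal{T}^*$ have characters $B_\lambda$, $T_\lambda$ and $\sum_{\square}(q^{a+1}t^{-l}+q^{-a}t^{l+1})$. For a $\Z/2$-graded $G$-equivariant vector bundle $\cE$,
$$\chi(\Hilb_n,\cE):=\sch H^\bullet(\Hilb_n,\cE)=\sum_{|\lambda|=n}\frac{\sch\cE|_{\mathfrak a_\lambda}}{\prod_{\square\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1})},$$
where the right side is expanded as a Laurent series in $zw$.
\end{enumerate}

\begin{defn}
A \term{factorizable bundle} is a sequence $(\cE_n)_{n\geq1}$ of $\Z/2$-graded $\widehat G$-equivariant vector bundles on $\Hilb_n$, with even equivariant isomorphisms $\add^*\cE_{a+b}\cong\cE_a\boxtimes\cE_b$. These isomorphisms are required to be associative, and commutative for the Koszul sign rule.
\end{defn}

By (H3) and (H4), the following are factorizable, and so are their duals and tensor products.
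\begin{itemize}
\item The trivial line bundles twisted by $(zw)^n$.
\item The line bundles $\cL$, given the parity of $n$.
\item The exterior algebras $\ext(V\otimes\cB)$, for a representation $V$ of $\Gamma$.
\item The even bundles $\cP(V)=(\cP\otimes V^{\otimes n})^{\fS_n}$, for a representation $V$ of $\Gamma$.
\end{itemize}

\section{Perverse Complexes}\label{perverse}

\subsection{The t-Structure}

Let $W\subset\E^I$ be a $\widehat G$-stable open set. Let $\D(W)$ be the bounded derived category of $\Z/2$-graded $\widehat G$-equivariant quasi-coherent sheaves on $W$. Its standard t-structure has halves $\D^{\leq0},\D^{\geq0}$ and cohomology sheaves $\cH^i$. For a stable closed set $Z$ with open complement $j$ there is the local cohomology triangle $R\Gamma_Z\cF\to\cF\to Rj_*j^*\cF$. These functors commute with forgetting the group. An object is \term{supported on} $Z$ if $j^*$ kills it, and \term{coherent} if its cohomology sheaves are coherent.

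\begin{defn}
Let $c:W\to\Z_{\geq0}$ be a bounded function such that $Z^i=\{c\geq i\}$ is closed and $\widehat G$-stable for all $i\in\Z$. Unless stated otherwise, $c=c_I$. Define
\begin{align*}
\pD^{\leq0}&=\{\cF:\cH^i\cF\text{ is supported on }Z^i\text{ for all }i\},\\
\pD^{\geq0}&=\{\cF:R\Gamma_{Z^i}\cF\in\D^{\geq i}\text{ for all }i\}.
\end{align*}
The objects of $\Perv(W)=\pD^{\leq0}\cap\pD^{\geq0}$ are called \term{perverse}.
\end{defn}

The next statement is an equivariant case of a construction in \cite{Kas}. We include the short proof.

\begin{prop}
The pair $(\pD^{\leq0},\pD^{\geq0})$ is a t-structure. In particular, $\Perv(W)$ is abelian.
\end{prop}

\begin{proof}
Both halves are closed under extensions and under the appropriate shift. Let $\cF\in\pD^{\leq0}$ and $\cG\in\pD^{\geq1}$. Then
$$\Hom(\cH^i\cF[-i],\cG)=\Hom(\cH^i\cF[-i],R\Gamma_{Z^i}\cG)=0$$
for all $i$, because $R\Gamma_{Z^i}\cG\in\D^{>i}$. Hence $\Hom(\cF,\cG)=0$.

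Now let $\cF$ be arbitrary. We construct maps $\cF\to\cG_0\to\cG_1\to\cdots$, each with fibre in $\pD^{\leq0}$, such that $R\Gamma_{Z^i}\cG_m\in\D^{>i}$ for all $i\leq m$. Take $\cG_0=\tau_{>0}\cF$. Given $\cG_{m-1}$, the object
$$R\Gamma_{Z^m}\cG_{m-1}=R\Gamma_{Z^m}R\Gamma_{Z^{m-1}}\cG_{m-1}$$
lies in $\D^{\geq m}$. Its $m$-th cohomology $\cN$ is the sheaf of sections of $\cH^mR\Gamma_{Z^{m-1}}\cG_{m-1}$ supported on $Z^m$. Let $\cG_m$ be the cone of $\cN[-m]\to\cG_{m-1}$. For $i\leq m$ we have a triangle
$$\cN[-m]\to R\Gamma_{Z^i}\cG_{m-1}\to R\Gamma_{Z^i}\cG_m .$$
On $\cH^m$ the first arrow is bijective for $i=m$ and injective for $i=m-1$. The long exact sequence now gives $R\Gamma_{Z^i}\cG_m\in\D^{>i}$ for all $i\leq m$.

Once $Z^{m+1}$ is empty we have $\cG_m\in\pD^{\geq1}$. The fibre of $\cF\to\cG_m$ lies in $\pD^{\leq0}$ by the octahedral axiom.
\end{proof}

For the inclusion $j$ of a stable open set, $j^*$ preserves both halves and $Rj_*$ preserves $\pD^{\geq0}$. So $j^*$ is exact on perverse objects and has the right adjoint ${}^pj_*={}^pH^0Rj_*$. This adjoint commutes with restriction to stable open sets, and $j^*\,{}^pj_*$ is the identity. A perverse object that vanishes on an open cover is zero.

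\subsection{Products and Gluing}

\begin{lem}\label{products}
Equip $W\times W'$ with the function $c+c'$. Then $\boxtimes$ maps $\Perv(W)\times\Perv(W')$ to $\Perv(W\times W')$, and is exact in each variable.
\end{lem}

\begin{proof}
Let $\cF,\cF'$ be perverse. We have $\cH^i(\cF\boxtimes\cF')=\bigoplus_{a+b=i}\cH^a\cF\boxtimes\cH^b\cF'$, which gives the support condition.

Let $j_a$ be the inclusion of $W\setminus Z^{a+1}$. Then $\cF$ is an iterated extension of the objects $Rj_{a*}j_a^*R\Gamma_{Z^a}\cF$, and likewise for $\cF'$. So $\cF\boxtimes\cF'$ is an iterated extension of objects $R(j_a\times j'_b)_*\cG$, where $\cG\in\D^{\geq a+b}$ is supported on a closed set on which $c+c'=a+b$. The local cohomology of such an object along $\{c+c'\geq i\}$ always lies in $\D^{\geq a+b}$, and it is zero if $i>a+b$. Thus $\cF\boxtimes\cF'\in\pD^{\geq0}$.

Exactness follows because $\boxtimes$ is triangulated in each variable.
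\end{proof}

\begin{lem}\label{gluing}
Let $j_\alpha:W_\alpha\to W$ be finitely many stable open subsets, and let $\cF,\cF'\in\Perv(W)$.
\begin{enumerate}[(a)]
\item Suppose that subobjects $\cG_\alpha\subset\cF|_{W_\alpha}$ agree on overlaps. There is a largest subobject $\cG\subset\cF$ with $\cG|_{W_\alpha}\subset\cG_\alpha$ for all $\alpha$, and it satisfies $\cG|_{W_\alpha}=\cG_\alpha$.
\item If the $W_\alpha$ cover $W$, then isomorphisms $\cF|_{W_\alpha}\cong\cF'|_{W_\alpha}$ that agree on overlaps come from a unique isomorphism $\cF\cong\cF'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By adjunction, the largest such subobject is the kernel of
$$\cF\to\bigoplus_\alpha{}^pj_{\alpha*}(\cF|_{W_\alpha}/\cG_\alpha).$$
Restrict this map to $W_\beta$. Every component kills $\cG_\beta$, because the subobjects agree on overlaps. The component with $\alpha=\beta$ has kernel exactly $\cG_\beta$.

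(b) Apply (a) to the graphs of the isomorphisms. The resulting subobject of $\cF\oplus\cF'$ projects isomorphically to each factor, since it does so locally. For uniqueness, a morphism that is locally zero has zero image.
\end{proof}

\subsection{The Small Diagonal}

Let $n=|I|\geq2$, so that $Z^{n-1}=\Sigma_I$ and $Z^n=\emptyset$. Let $j$ be the inclusion of $U^\circ_I$. From the definition, the perverse objects supported on $\Sigma_I$ are exactly the $\cN[1-n]$ with $\cN$ a sheaf supported on $\Sigma_I$. \emph{They all sit in the same cohomological degree.} This is the source of positivity.

\begin{defn}
An object of $\Perv(\E^I)$ is \term{minimal} if it has no nonzero subobject or quotient supported on $\Sigma_I$.
\end{defn}

\begin{lem}\label{minimal}
Let $\cF\in\Perv(\E^I)$.
\begin{enumerate}[(a)]
\item If $\cH^{n-1}\cF=0$ and $\cH^{n-1}R\Gamma_{\Sigma_I}\cF=0$, then $\cF$ is minimal.
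\item There are canonical subobjects $\cF'\subset\cF''\subset\cF$ such that $\cF'$ and $\cF/\cF''$ are supported on $\Sigma_I$ and $\cF''/\cF'$ is minimal.
\item An isomorphism over $U^\circ_I$ between two minimal objects extends uniquely to an isomorphism over $\E^I$.
\end{enumerate}
\end{lem}

\begin{proof}
For a sheaf $\cN$ supported on $\Sigma_I$,
$$\Hom(\cF,\cN[1-n])=\Hom(\cH^{n-1}\cF,\cN),\qquad \Hom(\cN[1-n],\cF)=\Hom(\cN,\cH^{n-1}R\Gamma_{\Sigma_I}\cF).$$
This proves (a).

For (b), put $\cF''=\tau_{\leq n-2}\cF$. It lies in $\pD^{\leq0}$. It also lies in $\pD^{\geq0}$, being an extension of $\cF$ and $\cH^{n-1}\cF[-n]$. So it is a subobject of $\cF$ with quotient $\cH^{n-1}\cF[1-n]$. By the first formula above, $\cF''$ has no nonzero quotient supported on $\Sigma_I$. Let $\cF'$ be the kernel of $\cF''\to{}^pj_*j^*\cF''$. This is the largest subobject of $\cF''$ supported on $\Sigma_I$, so $\cF''/\cF'$ is minimal.

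For (c), a minimal $\cF$ embeds in ${}^pj_*j^*\cF$. Suppose $\cG$ is another subobject of ${}^pj_*j^*\cF$ that restricts to $j^*\cF$. Then $\cF/(\cF\cap\cG)$ is supported on $\Sigma_I$, so it vanishes. Thus $\cF$ is the smallest subobject of ${}^pj_*j^*\cF$ restricting to $j^*\cF$. This description recovers $\cF$ canonically from $j^*\cF$.
\end{proof}

\section{Factorizable Families and Their Logarithms}\label{families}

\subsection{Factorizable Families}

External products over the blocks of a set partition are formed with the Koszul sign rule, for both the parity and the cohomological degree. They do not depend on an ordering of the blocks. Data attached to finite sets are called \term{natural} if they come with a compatible action of bijections.

\begin{defn}
A \term{factorizable family} is a natural collection of coherent objects $\cF_I\in\Perv(\E^I)$, one for each non-empty finite set $I$, with natural isomorphisms
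$$\gamma_\pi:\cF_I|_{U_\pi}\to\big(\boxtimes_{J\in\pi}\cF_J\big)|_{U_\pi}$$
for all set partitions $\pi$ of $I$. We require that $\gamma_{\hat1}$ be the identity, and that $\gamma_\sigma=(\boxtimes_{J\in\pi}\gamma_{\sigma|_J})\circ\gamma_\pi$ on $U_\sigma$ whenever $\sigma\leq\pi$.
\end{defn}

\begin{prop}\label{pushforward}
If $(\cE_n)$ is a factorizable bundle, then $\cF_I=Rf_*\rho^*\cE_{|I|}$ is a factorizable family. Moreover, $H^\bullet(\E^n,\cF_{[n]})^{\fS_n}=H^\bullet(\Hilb_n,\cE_n)$.
\end{prop}

\begin{proof}
Let $n=|I|$. By (H2), $R^if_*\rho^*\cE_n$ is coherent and is supported where $c_I\geq i$. So $\cF_I\in\pD^{\leq0}$.

The locus $c_I=e$ has dimension $2(n-e)$, so by (H2) its preimage has dimension $2n-e$. Hence $f^{-1}(Z^i)$ has codimension at least $i$ in $\Iso_I$. Since $\Iso_I$ is Cohen--Macaulay and $\rho^*\cE_n$ is locally free, $R\Gamma_{f^{-1}(Z^i)}\rho^*\cE_n\in\D^{\geq i}$. Applying $Rf_*$ gives $R\Gamma_{Z^i}\cF_I\in\D^{\geq i}$. So $\cF_I$ is perverse.

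The isomorphisms $\gamma_\pi$ come from (H4), the factorization of $\cE$ and the K\"unneth formula. Each of these is associative and commutative. Finally, $H^\bullet(\E^n,\cF_{[n]})=H^\bullet(\Hilb_n,\cE_n\otimes\cP)$ and $\cP^{\fS_n}=\cO$.
\end{proof}

We now describe the families to which all others will be compared. Suppose we are given natural coherent sheaves $\cN_J\in\D(\E^J)$ supported on $\Sigma_J$. Put
\begin{equation}\label{free}
\cK_J=\cN_J[1-|J|],\qquad \cK_\tau=\boxtimes_{J\in\tau}\cK_J,\qquad \cS_I=\bigoplus_{\tau}\cK_\tau,\qquad \cS^\circ_I=\bigoplus_{\tau\neq\hat1}\cK_\tau,
\end{equation}
where $\tau$ runs over set partitions of $I$. Note that $\cS_I^\circ$ involves only the $\cN_J$ with $|J|<|I|$. The object $\cK_\tau$ is supported on $\Sigma_\tau$, which misses $U_\pi$ unless $\tau\leq\pi$. This gives canonical identifications
\begin{equation}\label{free factorization}
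\cS_I|_{U_\pi}=\big(\boxtimes_{J\in\pi}\cS_J\big)|_{U_\pi},
\end{equation}
which are transitive under refinement of $\pi$.

Write $\E^J=\E\times\E^J_0$, where $\E^J_0$ consists of the configurations with sum zero. Translations act on the first factor only. Equivariance therefore gives
\begin{equation}\label{center of mass}
\cN_J=\cO_\E\boxtimes\cN^0_J,
\end{equation}
where $\cN^0_J$ is a sheaf of finite length supported at the origin of $\E^J_0$.

\begin{lem}\label{free is minimal}
Every $\cK_\tau$ lies in $\Perv(\E^I)$. It is minimal if $\tau\neq\hat1$.
\end{lem}

\begin{proof}
Let $n=|I|$ and $e=n-|\tau|$. By \eqref{center of mass}, after forgetting the group, $\cK_\tau$ is an iterated extension of copies of $\cO_{\Sigma_\tau}[-e]$. Since $\Sigma_\tau\subset Z^e$, it lies in $\pD^{\leq0}$, and it satisfies the local cohomology condition for $i\leq e$.

For $e<i\leq n-1$, the set $Z^i\cap\Sigma_\tau$ has codimension $2(i-e)$ in the smooth variety $\Sigma_\tau$. Hence
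$$R\Gamma_{Z^i}\cK_\tau\in\D^{\geq e+2(i-e)}\subset\D^{>i}.$$
So $\cK_\tau$ is perverse. If $\tau\neq\hat1$ then $e<n-1$, and Lemma \ref{minimal}(a) applies.
\end{proof}

\subsection{The Filtration Theorem}

A \term{filtration} of a perverse object $\cF$ will mean an increasing family of subobjects $F_a$, $a\in\Q$, of the following form. There are numbers $a_1<\dots<a_m$ such that $F_a=0$ for $a<a_1$, $F_a=F_{a_i}$ for $a_i\leq a<a_{i+1}$, and $F_a=\cF$ for $a\geq a_m$. The associated graded object $\gr\cF$ is $\Q$-graded.

An external product of filtered objects has the filtration $F_a=\sum_{b+b'\leq a}F_b\boxtimes F_{b'}$. By the exactness in Lemma \ref{products}, its associated graded is the external product of the associated graded objects.

\begin{thm}\label{filtration}
Let $(\cF_I)$ be a factorizable family. There exist natural filtrations on the $\cF_I$, natural $\Q$-graded coherent sheaves $\cN_I$ supported on $\Sigma_I$, and natural graded isomorphisms
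$$\phi_I:\gr\cF_I\to\cS_I,$$
with $\cS_I$ as in \eqref{free}, such that for every set partition $\pi$ of $I$:
\begin{enumerate}[(i)]
\item $\gamma_\pi$ is an isomorphism of filtered objects;
\item on $U_\pi$ we have $\phi_I=(\boxtimes_{J\in\pi}\phi_J)\circ\gr\gamma_\pi$, under the identification \eqref{free factorization}.
\end{enumerate}
\end{thm}

\begin{proof}
We induct on $n=|I|$. If $n=1$ then $\cF_I$ is a sheaf. We place it in degree $0$ and take $\cN_I=\cF_I$. Let $n\geq2$, and assume that everything has been constructed for smaller sets. Then $\cS_I^\circ$ is defined, and it is $\Q$-graded, coherent and minimal by Lemma \ref{free is minimal}.

\emph{Step 1: the open cover.} For $\pi\neq\hat1$, use $\gamma_\pi$ to transport the product filtration to $\cF_I|_{U_\pi}$. We obtain graded isomorphisms
$$\psi_\pi=(\boxtimes_{J\in\pi}\phi_J)\circ\gr\gamma_\pi:\ \gr(\cF_I|_{U_\pi})\to\cS^\circ_I|_{U_\pi}.$$
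Let $\sigma\leq\pi$. Apply (i) and (ii) to each block $J$ of $\pi$ and the set partition $\sigma|_J$, and use the transitivity of $\gamma$. This shows that the filtration and the isomorphism attached to $\pi$ restrict on $U_\sigma$ to those attached to $\sigma$. Since $U_\pi\cap U_{\pi'}=U_{\pi\wedge\pi'}$, these data agree on overlaps.

\emph{Step 2: gluing.} Let $a_1<\dots<a_m$ consist of $0$ and the degrees that occur in $\cS_I^\circ$. The filtrations of Step 1 jump only at these numbers. By Lemma \ref{gluing}(a), there is a largest subobject $\cG_i\subset\cF_I$ that restricts to $F_{a_i}$ on every $U_\pi$ with $\pi\neq\hat1$. Setting $\cG_0=0$, we have
$$0=\cG_0\subset\cG_1\subset\dots\subset\cG_m=\cF_I .$$
Put $\cQ_i=\cG_i/\cG_{i-1}$. By Lemma \ref{gluing}(b), the $\psi_\pi$ glue to an isomorphism over $U^\circ_I$ from $\cQ_i$ to the part of $\cS_I^\circ$ of degree $a_i$.

\emph{Step 3: crossing the small diagonal.} Let $\cQ_i'\subset\cQ_i''\subset\cQ_i$ be as in Lemma \ref{minimal}(b). By Lemma \ref{minimal}(c), the isomorphism of Step 2 extends uniquely to an isomorphism from $\cQ_i''/\cQ_i'$ to the part of $\cS_I^\circ$ of degree $a_i$.

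Choose a rational $\epsilon>0$, depending only on $n$, with $2\epsilon<a_{i+1}-a_i$ for all $i$. Filter $\cF_I$ by letting $F_{a_i-\epsilon}$, $F_{a_i}$ and $F_{a_i+\epsilon}$ be the preimages in $\cG_i$ of $\cQ_i'$, $\cQ_i''$ and $\cQ_i$. Define
$$\cK_I=\bigoplus_i\big(\cQ_i'\oplus\cQ_i/\cQ_i''\big),$$
with the two summands in degrees $a_i-\epsilon$ and $a_i+\epsilon$. This object is perverse and supported on $\Sigma_I$, so it equals $\cN_I[1-n]$ for a sheaf $\cN_I$. We obtain
$$\phi_I:\gr\cF_I\cong\cS_I^\circ\oplus\cK_I=\cS_I .$$
Over $U_I^\circ$ the filtration and the isomorphism are those of Step 1, so (i) and (ii) hold. Every construction was canonical once $\epsilon$ was fixed, so the new data are natural.

\emph{Step 4: coherence.} Let $\overline{\cH}{}^i$ denote cohomology taken in the Serre quotient of quasi-coherent sheaves by coherent sheaves. Each graded piece of $\cF_I$ is either coherent or a sheaf in degree $n-1$. By induction along the filtration, $\overline{\cH}{}^i(F_a)=0$ for all $a$ and all $i\neq n-1$. The long exact sequences then show that $\overline{\cH}{}^{n-1}\cF_I$ is an iterated extension of the images of the graded pieces of $\cN_I$. But $\overline{\cH}{}^{n-1}\cF_I=0$, since $\cF_I$ is coherent. Hence $\cN_I$ is coherent.
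\end{proof}

\subsection{Euler Characteristics}

\begin{thm}\label{log theorem}
For every factorizable bundle $(\cE_n)$ there are finite-dimensional $\Z/2$-graded representations $K_n$ of $G$ such that
\begin{equation}\label{log formula}
1+\sum_{n\geq1}\chi(\Hilb_n,\cE_n)\,u^n=\Exp\Big[\frac1M\sum_{n\geq1}(-1)^{n-1}\sch(K_n)\,u^n\Big].
\end{equation}
If a central element of $\Gamma$ acts on $\cE_n$ as a scalar $\eta_n$ times the parity operator, then it acts on $K_n$ in the same way.
\end{thm}

\begin{proof}
Apply Theorem \ref{filtration} to the family of Proposition \ref{pushforward}. The filtration of $\cF_{[n]}$ is stable under $\fS_n$ and has coherent steps. So the associated long exact sequences in cohomology are $G\times\fS_n$-equivariant, and their terms have well-defined characters, which are Laurent series in $zw$. Therefore
$$\chi(\Hilb_n,\cE_n)=\sch H^\bullet(\E^n,\cS_{[n]})^{\fS_n}.$$
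By \eqref{free} and the K\"unneth formula,
$$\C\oplus\bigoplus_{n\geq1}H^\bullet(\E^n,\cS_{[n]})^{\fS_n}=\Sym\Big(\bigoplus_{n\geq1}H^\bullet(\E^n,\cK_{[n]})^{\fS_n}\Big).$$
Let $K_n=H^0(\E^{[n]}_0,\cN^0_{[n]})^{\fS_n}$. By \eqref{center of mass}, $H^\bullet(\E^n,\cK_{[n]})^{\fS_n}$ is $\C[x,y]\otimes K_n$, placed in degree $n-1$. Its supercharacter is $(-1)^{n-1}\sch(K_n)/M$. This gives \eqref{log formula}.

A central element of $\Gamma$ and the parity operator both act as natural automorphisms of all perverse objects. So a relation between them on $\cF_{[n]}$ passes to its subquotients, and hence to $K_n$.
\end{proof}

\section{Positivity of the Hausel--Letellier--Rodriguez-Villegas Polynomials}\label{hlv section}

\subsection{The Bundle Attached to a Surface}

We first recall the action of $Sp_{2g}$ that occurs in skew Howe duality \cite{Howe}. Let $E$ be a symplectic vector space of dimension $2n$. Then $E\otimes\C^{2g}$ is an orthogonal space with maximal isotropic subspace $E\otimes\C^g$, and its spinor module is $\ext(E\otimes\C^g)$. Restricting the spin representation gives an action of $Sp_{2g}$ with the following properties.
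\begin{itemize}
\item It preserves parity and commutes with $Sp(E)$.
\item The torus element with eigenvalues $v_1^{\pm1},\dots,v_g^{\pm1}$ acts on $\ext^{p_1}E\otimes\dots\otimes\ext^{p_g}E$ by $\prod_jv_j^{p_j-n}$.
\item It takes orthogonal direct sums of symplectic spaces to tensor products.
\end{itemize}

The symplectic form on $\Hilb_n$ has weight $qt=(zw)^2$. So $\cW=(zw)^{-1}\mathcal{T}^*$ is a $\widehat G$-equivariant symplectic vector bundle. By (H3) and the properties above, $\ext(\cW\otimes\C^g)$ is a factorizable bundle with an action of $Sp_{2g}$.

Choose finite-dimensional vector spaces $V_0,\dots,V_k$, and let
$$\Gamma=Sp_{2g}\times GL(V_0)\times\dots\times GL(V_k).$$
Specialize $Y$ to the character of $V_0$, and $X_i$ to the character of $V_i$. Define the factorizable bundle
$$\cE_n=(zw)^{gn}\,\cL^{\otimes(r+g-1)}\otimes\ext(\cW\otimes\C^g)\otimes\ext(V_0\otimes\cB)\otimes\bigotimes_{i=1}^k\cP(V_i).$$

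\begin{lem}\label{omega is chi}
We have $\widehat\Omega=1+\sum_{n\geq1}\chi(\Hilb_n,\cE_n)u^n$. The central element $(-1,-1,1,\dots,1)$ of $\Gamma$ acts on $\cE_n$ as $(-1)^{(r-1)n}$ times the parity operator.
\end{lem}

\begin{proof}
Let $|\lambda|=n$. The supercharacter of $\cL$ at $\mathfrak a_\lambda$ is $(-1)^nT_\lambda$. Cell by cell one checks that
\begin{align*}
N_\lambda(v)&=(zw)^n(-1)^nT_\lambda\cdot v^{-n}\prod_{\square\in\lambda}\Big(1-v\frac{q^{a+1}t^{-l}}{zw}\Big)\Big(1-v\frac{q^{-a}t^{l+1}}{zw}\Big),\\
\prod_{\square\in\lambda}(q^{a+1}-t^l)(q^a-t^{l+1})&=(-1)^nT_\lambda\prod_{\square\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1}).
\end{align*}
By the first identity, $(zw)^{gn}\cL^{\otimes g}\otimes\ext(\cW\otimes\C^g)$ has supercharacter $\prod_jN_\lambda(v_j)$ at $\mathfrak a_\lambda$. The bundles $\ext(V_0\ot\cB)$ and $\cP(V_i)$ contribute $\Exp[-YB_\lambda]$ and $\Ht_\lambda[X_i]$. Now (H5) and the second identity give \eqref{omega hat}.

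Consider the summand of $\cE_n$ with exterior degree $p$ in $\cW\otimes\C^g$ and exterior degree $d$ in $V_0\otimes\cB$. It has parity $(r+g-1)n+p+d$, and the central element acts on it by $(-1)^{p-gn+d}$. This proves the second claim.
\end{proof}

\subsection{First Main Theorem}

\begin{thm}[First Main Theorem]\label{first main}
For all $g,k\geq0$, $r\in\Z$, and all $n,\bmu,\nu$, the function
$$(-1)^{rn+|\nu|}\ \mathbb{S}_{n,\bmu,\nu}(z,w;-v_1,\dots,-v_g)$$
is the character of a finite-dimensional representation of $SL_2\times\C^*\times Sp_{2g}$. If $r\geq0$, it is a polynomial in $z$ and $w$.
\end{thm}

\begin{proof}
Take $\dim V_0\geq\ell(\nu)$ and $\dim V_i\geq n$ for $i\geq1$. Specializing the alphabets commutes with $\Log$ and does not change the coefficient in question. Since $(q-1)(1-t)=-M$, Theorem \ref{log theorem} and Lemma \ref{omega is chi} give
$$(q-1)(1-t)\Log\widehat\Omega=\sum_{n\geq1}(-1)^n\sch(K_n)u^n .$$
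They also show that the parity operator on $K_n$ is $(-1)^{(r-1)n}$ times the action of $(-1,-1,1,\dots,1)$. Thus $(-1)^n\sch K_n$ is $(-1)^{rn}$ times the ordinary character of $K_n$, evaluated after negating each $v_j$ and each letter of $Y$.

Negating the letters of $Y$ multiplies $s_\nu[Y]$ by $(-1)^{|\nu|}$. So the function in the statement is the character of the multiplicity space in $K_n$ of the irreducible representation of $GL(V_0)\times\dots\times GL(V_k)$ with highest weight $(\nu,\mu^1,\dots,\mu^k)$.

If $r\geq0$, every coefficient in \eqref{omega hat} is regular at $w=0$ as a rational function of $w$. This property is preserved by $\Log$, so no negative power of $w$ occurs. Characters of $SL_2\times\C^*$ are symmetric in $z$ and $w$, so no negative power of $z$ occurs either.
\end{proof}

For $k\geq 1$ put $d_{\bmu}=n^2(2g-2+k)-\sum_{i,j}(\mu^i_j)^2+2$. If $\mathcal{M}_{\bmu}$ is non-empty, it is smooth of pure dimension $d_{\bmu}$ \cite{HLV}. Mellit \cite{M20} proved that its compactly supported Poincar\'e polynomial, in the variable $w$, is $w^{d_{\bmu}}\HH_{\bmu}(-1,w)$. We use this only for the last two sentences of the next corollary. They supply the statement on degrees that accompanies Conjecture \ref{hlv conj} in \cite{HLV}.

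\begin{cor}\label{hlv cor}
Conjecture \ref{hlv conj} is true. More precisely, $\HH_{\bmu}(-z,w)$ is a non-negative integer combination of the polynomials
$$(zw)^b\,(z^{2e}+z^{2e-2}w^2+\dots+w^{2e}),\qquad b,e\geq0 .$$
For $k\geq 1$, it vanishes if $\mathcal{M}_{\bmu}$ is empty. Otherwise it has degree $d_{\bmu}$ in each variable.
\end{cor}

\begin{proof}
Take $r=0$ and $\nu=\emptyset$. The factors of $N_\lambda(v)$ are $q^{2a+1}+t^{2l+1}-q^at^l(zwv+zwv^{-1})$. So the coefficients of $\widehat\Omega$ lie in the ring generated over $\Q(q,t)$ by the $zwv_j$ and $zwv_j^{-1}$. This ring is stable under all $p_d$, so it also contains the coefficients of $\Log\widehat\Omega$. It is fixed by $(z,v)\mapsto(-z,-v)$. Therefore
$$\mathbb{S}_{n,\bmu,\emptyset}(-z,w;1,\dots,1)=\mathbb{S}_{n,\bmu,\emptyset}(z,w;-1,\dots,-1).$$
By Theorem \ref{first main}, the right side is a polynomial and a character of $SL_2\times\C^*$. Schur functions are monomial positive, so the same holds for $\HH_{\bmu}(-z,w)$. The displayed polynomials are the irreducible characters with no negative exponents.

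By positivity, setting $z=-1$ in $\HH_{\bmu}(z,w)$ causes no cancellation. So $\HH_{\bmu}=0$ if $\mathcal{M}_{\bmu}$ is empty. Otherwise the compactly supported Poincar\'e polynomial has degree $2d_{\bmu}$, and $\HH_{\bmu}$ has degree $d_{\bmu}$ in $w$. By symmetry it has the same degree in $z$.
\end{proof}

\begin{example}
Let $g=r=0$, $Y=0$ and $n=2$. Then $\Iso_{[2]}$ is the blow-up of $\E^2$ along the diagonal, whose ideal we call $\mathfrak m$. We have $\cP(V)=\Sym^2V\oplus(\ext^2V\otimes\cL)$. Suppose that exactly $j\geq2$ of the $\mu^i$ equal $(1,1)$. The corresponding summand of $\cE_2$ is $\cL^{\otimes(j-1)}$, which gives the perverse object $\mathfrak m^{j-1}$. Its filtration is the exact sequence
$$0\to(\cO/\mathfrak m^{j-1})[-1]\to\mathfrak m^{j-1}\to\cO\to0$$
in $\Perv(\E^2)$. Taking $\fS_2$-invariants selects the degrees congruent to $j-1$ modulo $2$, so
$$\mathbb{S}_{2,\bmu,\emptyset}=h_{j-3}[q+t]+h_{j-5}[q+t]+\cdots .$$
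For $j\leq 1$ the coefficient is zero. With four punctures, all of type $(1,1)$, this gives $\HH_{\bmu}=z^2+w^2+4$. This is the known answer for an affine cubic surface.
\end{example}

Taking $g=r=0$ and $k=2$ gives a statement about the Delta operators alone, and so, by Remark \ref{psi remark}, about the operators $\Psi_F$.

\begin{cor}
Let the Delta operators act in the alphabet $X_1$. Then
$$\sum_\nu(-1)^{|\nu|}s_{\nu'}[Y]\,\Delta_{s_\nu}\Exp\Big[-\frac{X_1X_2}{M}\Big]=\Exp\Big[-\frac1M\sum_{\alpha,\beta,\nu}(-1)^{|\nu|}c^\nu_{\alpha\beta}\,s_\alpha[X_1]s_\beta[X_2]s_\nu[Y]\Big],$$
where each $c^\nu_{\alpha\beta}$ is a non-negative integer combination of Schur polynomials in $q,t$.
\end{cor}

\begin{proof}
The Cauchy identity for the $\Ht_\lambda$ says that $\Exp[-X_1X_2/M]$ is \eqref{omega} with $g=0$, $k=2$ and $u=1$. We also have $\Exp[-YB_\lambda]=\sum_\nu(-1)^{|\nu|}s_{\nu'}[Y]s_\nu[B_\lambda]$. So the left side is $\widehat\Omega$, and Theorem \ref{first main} applies. For $g=0$ the coefficients involve only $q$ and $t$.
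\end{proof}

\section{Schur Positivity of Macdonald Cumulants}\label{cumulant section}

In a cumulant the subschemes collide along a line instead of in the plane. The strict inequality in Lemma \ref{free is minimal} is then lost. In exchange, the factorization isomorphisms extend to inclusions of free modules, and these form an explicit complex.

Fix non-empty partitions $\lambda^1,\dots,\lambda^m$ of total size $n$. Let
$$A=\C[a_1,\dots,a_m],\qquad R=A[x_1,y_1,\dots,x_n,y_n],$$
where the $a_j$ and $x_i$ have weight $q$ and the $y_i$ have weight $t$. In this section $\pi$ and $\sigma$ are set partitions of $[m]$. We write $\delta_\sigma$ for the product of the $a_j-a_{j'}$ over all $j<j'$ lying in different blocks of $\sigma$.

\subsection{A Diagram of Free Modules}

For a partition $\lambda$ of $d$, the fibre of $\cP$ at $\mathfrak a_\lambda$ is a quotient $\C[x_1,y_1,\dots,x_d,y_d]/\mathfrak b_\lambda$. The ideal $\mathfrak b_\lambda$ is bihomogeneous and $\fS_d$-stable, and its only zero is the origin.

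\begin{defn}
A \term{colouring} is a map $\xi:[n]\to[m]$ with $|\xi^{-1}(j)|=|\lambda^j|$ for all $j$. Let $\mathfrak b_\xi\subset R$ be the ideal generated by the $\mathfrak b_{\lambda^j}$, where $\mathfrak b_{\lambda^j}$ is evaluated on the pairs $(x_i-a_j,y_i)$ with $\xi(i)=j$. Put $Q=\bigoplus_\xi R/\mathfrak b_\xi$.

Two colourings $\xi,\xi'$ are \term{$\pi$-equivalent} if $\xi(i)$ and $\xi'(i)$ lie in the same block of $\pi$ for all $i$. Define
$$Q_\pi=\bigoplus_{\Xi}\ R\Big/\bigcap_{\xi\in\Xi}\mathfrak b_\xi\ \subset\ Q,$$
where $\Xi$ runs over the $\pi$-equivalence classes.
\end{defn}

The module $Q$ is free of finite rank over $A$. The group $\fS_n$ acts on it by permuting the variables and the colourings, and each $Q_\pi$ is a bigraded $\fS_n$-stable submodule. Clearly $Q_\pi\subset Q_\sigma$ when $\sigma\leq\pi$.

\begin{lem}\label{diagram}
\begin{enumerate}[(a)]
\item We have $Q_\pi[\delta_\sigma^{-1}]=Q_{\pi\wedge\sigma}[\delta_\sigma^{-1}]$.
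\item The $A$-module $Q_\pi$ is free, with Frobenius series $(1-q)^{-m}\prod_{J\in\pi}\Ht_{\lambda^J}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The zero set of $\mathfrak b_\xi$ is given by $x_i=a_{\xi(i)}$ and $y_i=0$ for all $i$. Suppose $\xi$ and $\xi'$ are $\pi$-equivalent but not $(\pi\wedge\sigma)$-equivalent. Then $\xi(i)$ and $\xi'(i)$ lie in different blocks of $\sigma$ for some $i$. So $\mathfrak b_\xi$ and $\mathfrak b_{\xi'}$ become comaximal when $\delta_\sigma$ is inverted. The claim follows from the Chinese remainder theorem.

(b) First let $\pi=\hat1$. For $i\geq0$ put $f_i=\prod_j(x-a_j)^{\lambda^j_{i+1}}$. Since $f_{i+1}$ divides $f_i$, the sum $\bigoplus_iy^if_iA[x]$ is an ideal of $A[x,y]$. The quotient is free of rank $n$ over $A$. We obtain a torus-equivariant map
$$\varphi:\Spec A\to\Hilb_n,\qquad \varphi(0)=\mathfrak a_{\lambda^{[m]}}.$$
By (H1), $\varphi^*\cP$ is a graded projective, hence free, $A$-module with Frobenius series $(1-q)^{-m}\Ht_{\lambda^{[m]}}$. It has the form $R/\mathfrak c$, because $\Iso_{[n]}$ is closed in $\Hilb_n\times\E^n$.

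Where the $a_j$ are distinct, $\varphi(a)$ is the disjoint union of the subschemes defined by the $\mathfrak a_{\lambda^j}$, translated to the points $(a_j,0)$. By (H4) and translation equivariance, $\mathfrak c$ and $\bigcap_\xi\mathfrak b_\xi$ agree over this open set. Both quotients of $R$ are torsion-free over $A$, so the two ideals are equal. Thus $Q_{\hat1}=\varphi^*\cP$.

For general $\pi$, a class $\Xi$ is the same as a decomposition $[n]=\bigsqcup_{J\in\pi}I_J$ with $|I_J|=|\lambda^J|$. The corresponding summand is the image of $R$ in $\bigoplus_{\xi\in\Xi}R/\mathfrak b_\xi$. This map is a tensor product over $\C$, with one factor for each block $J$. So its image is the tensor product of the modules $Q_{\hat1}$ attached to the subfamilies $(\lambda^j)_{j\in J}$. Hence $Q_\pi$ is induced from this tensor product, and the claim follows from the first case.
\end{proof}

\subsection{Second Main Theorem}

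\begin{defn}
For $p\geq1$, let $C^p$ be the module of functions $\theta$ on chains $\pi_1>\dots>\pi_p$ of set partitions different from $\hat1$, with $\theta(\pi_1,\dots,\pi_p)\in Q_{\pi_p}$. Let $C^0=Q_{\hat1}$, regarded as functions on the empty chain. The \term{cumulant complex} is $C^\bullet$ with the differential
$$(d\theta)(\pi_1,\dots,\pi_{p+1})=\sum_{i=1}^{p+1}(-1)^{i-1}\theta(\pi_1,\dots,\widehat{\pi_i},\dots,\pi_{p+1}).$$
\end{defn}

This is a subcomplex of the augmented cochain complex of an order complex with coefficients in $Q$. It consists of free $A$-modules in degrees $0,\dots,m-1$.

\begin{lem}\label{contractible}
If $\sigma\neq\hat1$, the complex $C^\bullet[\delta_\sigma^{-1}]$ has an $A$-linear contracting homotopy.
\end{lem}

\begin{proof}
Extend cochains by zero to weakly decreasing chains with a repeated entry. Write $\pi'=\pi\wedge\sigma$, and define
\begin{align*}
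(\beta\theta)(\pi_1,\dots,\pi_p)&=\theta(\pi_1',\dots,\pi_p'),\\
(h_1\theta)(\pi_1,\dots,\pi_p)&=\sum_{i=1}^p(-1)^{i-1}\theta(\pi_1,\dots,\pi_i,\pi_i',\dots,\pi_p'),\\
(h_2\theta)(\pi_1,\dots,\pi_p)&=\theta(\sigma,\pi_1',\dots,\pi_p').
\end{align*}
The maps $h_1$ and $h_2$ are the prism and cone operators for the relations $\pi\geq\pi'\leq\sigma$. On cochains with values in $Q$ they satisfy the usual identities
$$dh_1+h_1d=\beta-\mathrm{id},\qquad dh_2+h_2d=\beta .$$
For $\theta\in C^\bullet$, the displayed values lie in $Q_{\pi_p\wedge\sigma}$, or in $Q_\sigma$ when $p=0$. By Lemma \ref{diagram}(a), after inverting $\delta_\sigma$ these modules equal $Q_{\pi_p}$ and $Q_{\hat1}$. So $h_2-h_1$ preserves $C^\bullet[\delta_\sigma^{-1}]$ and contracts it.
\end{proof}

\begin{thm}[Second Main Theorem]\label{second main}
The cohomology of $\overline C{}^\bullet=C^\bullet/a_mC^\bullet$ is finite-dimensional and concentrated in degree $m-1$, and
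$$\Frob H^{m-1}(\overline C{}^\bullet)=\kappa(\lambda^1,\dots,\lambda^m).$$
In particular, Conjecture \ref{dolega conj} is true.
\end{thm}

\begin{proof}
The complex $\overline C{}^\bullet$ consists of finitely generated free modules over $\overline A=\C[a_1,\dots,a_{m-1}]$. At any point of $\Spec\overline A$ other than the origin, the numbers $a_1,\dots,a_{m-1},0$ are not all equal. So some $\delta_\sigma$ with $\sigma\neq\hat1$ is nonzero there. By Lemma \ref{contractible}, the cohomology is supported at the origin, and is therefore finite-dimensional.

We now apply the acyclicity lemma, whose proof in this case is one line. Local cohomology of $\overline A$ at the origin is concentrated in degree $m-1$, so
$$\overline C{}^\bullet\simeq R\Gamma_{\{0\}}\overline C{}^\bullet\simeq H^{m-1}_{\{0\}}(\overline A)\otimes_{\overline A}\overline C{}^\bullet[1-m].$$
The right side lives in degrees at least $m-1$, and the left side in degrees at most $m-1$. Hence only $H^{m-1}$ can be nonzero.

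By Philip Hall's theorem, the signed count of chains descending from $\hat1$ to $\pi$ is the value of the M\"obius function, which is $(-1)^{|\pi|-1}(|\pi|-1)!$ \cite[\S\S3.8, 3.10]{Sta}. With Lemma \ref{diagram}(b) this gives
$$(-1)^{m-1}\Frob H^{m-1}(\overline C{}^\bullet)=\frac1{(1-q)^{m-1}}\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{J\in\pi}\Ht_{\lambda^J}.$$
This is the stated formula. All weights in $R$ are monomials in $q,t$ with non-negative exponents, so the Schur coefficients lie in $\Z_{\geq0}[q,t]$.
\end{proof}

\begin{example}
For $m=2$ the module is $Q/(Q_{\hat1}+a_2Q)$. If $\lambda^1=\lambda^2=(1)$, then after setting $a_2=0$ we have $Q=\C[a_1]^2$, and $Q_{\hat1}$ consists of the pairs with equal constant terms. The quotient is the sign representation, in agreement with
$$\kappa((1),(1))=\frac{\Ht_{(2)}-s_1^2}{q-1}=s_{11}.$$
\end{example}

\begin{remark}
Two natural questions remain. The first is to identify the weight spaces of $K_n$ with the associated graded of the weight filtration on the cohomology of $\mathcal{M}_{\bmu}$, compatibly with $SL_2\times Sp_{2g}$. This would prove the mixed Hodge conjecture of \cite{HLV}. The second is to extend Theorem \ref{first main} from the zero weight space to the whole spectrum found in \cite{BW23}.
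\end{remark}

\end{document}
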